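\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\sB}{\sigma_{\mathrm{B}}}
\newcommand{\sS}{\sigma_{\mathrm{S}}}
\newcommand{\sC}{\sigma_{\mathrm{C}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Optimal Conductivity Bounds for Random Cell Materials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
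A cell material is obtained by cutting space into cells and giving every cell an independent conductivity. For every uniformly elliptic distribution, we determine the exact range of effective conductivities of isotropic cell materials in the plane. For two phases, one end of this range is Bruggeman's effective medium formula, which is therefore a rigorous bound. In every dimension, we also find the optimal two-phase lower bound when the better conductor is in the majority. The cells may be arbitrarily irregular: we argue on a thinned geometry and remove the thinning afterwards. The planar bounds carry over to the square lattice, where they show that the conductivity of supercritical bond percolation is at most $2p-1$.
\end{abstract}

\tableofcontents

\section*{Introduction}

In 1935, Bruggeman \cite{Bru35} proposed to compute the conductivity of a mixture by embedding each grain into the unknown effective medium. If the grain conductivities have distribution $\mu$, his rule in the plane is
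\begin{equation}\label{eq:Bruggeman}
\int\frac{t-\sB}{t+\sB}\dx\mu(t)=0\,.
\end{equation}
It reproduces Dykhne's exact value for self-dual distributions \cite{Dyk71}, and Kirkpatrick \cite{Kir73} found it to be remarkably accurate for resistor networks. Milton \cite{Mil85} later showed that it is realized by a hierarchical packing, see also \cite{Ave87}. For an ordinary random medium, its relation to the true conductivity has mostly been studied by simulations and by perturbation expansions such as \cite{FK02}.

The natural class of media for this question was introduced by Miller \cite{Mil69} in 1969. Space is divided into cells of arbitrary shapes and sizes, and the cells receive independent conductivities with distribution $\mu$. Random checkerboards and colored Voronoi tessellations are examples. Miller showed that independence alone improves the Hashin--Shtrikman bounds \cite{HS62}. His bounds were sharpened by Milton \cite{Mil81}, see \cite[Chapters 21--22]{Tor02} for an overview. Bruno \cite{Bru90} found further relations between the Taylor coefficients of such materials, which Bruno and Golden \cite{BG90} turned into bounds for the square lattice. All these bounds use finitely many Taylor coefficients. They are tight at weak contrast but do not detect the percolation threshold. To our knowledge, the basic question has remained open: \emph{which effective conductivities can a cell material have?}

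In this work, we answer the question in the plane, for any number of phases. For two phases, the range is the interval with end points
\[
\sB\qquad\text{and}\qquad\sqrt{AH}\,,
\]
where $A$ and $H$ are the arithmetic and the harmonic mean of $\mu$. In dimension $d\geq3$, we find the optimal two-phase lower bound whenever the better conductor has probability at least $\frac12$. For smaller probabilities we improve the known lower bound without proving optimality, and we obtain no new upper bound for $d\geq3$.

For supercritical bond percolation on $\Z^2$, the conductivity turns out to be at most $2p-1$. Earlier upper bounds near the threshold have an unspecified exponent \cite[Chapter 11]{Kes82} or are expressed through other percolation quantities \cite{CC86}. Golden \cite{Gol92} obtained a conductivity exponent of at least $1$ for a hierarchical model of the backbone. Recent progress on the lattice concerns smoothness in $p$ \cite{GZ25} and exponents in high dimensions \cite{GHL26}.

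\medskip
\noindent Two issues have to be dealt with:
\begin{enumerate}
\item No regularity of the cells can be assumed. Our extremal geometries are themselves limits of space-filling packings on infinitely many scales.
\item An optimal bound has to use the independence of the cells to all orders.
\end{enumerate}
For the first issue, we use a scheme resembling the one that Heida, Jahnel and Vu \cite{HJV21} designed for irregular perforations: thin out the geometry, work with what is left, and remove the thinning through the convergence of effective conductivities. Planar duality enters in its quadratic form, which goes back to Keller \cite{Kel64}. We proceed as follows:
\begin{enumerate}
\item We thin the geometry down to finitely many cells (see Corollary \ref{cor:finite}).
\item We exchange $\mu$ for a multiple of its dual, one cell at a time as in Lindeberg's method (see Theorem \ref{thm:comparison}). Each exchange has a sign because of the integral representation of Bergman \cite{Ber78} and Golden--Papanicolaou \cite{GP83}.
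\item In higher dimensions, we use the translation method \cite[Chapter 24]{Mil02} with the null Lagrangian of \cite{ACLM88}. We expand the field in the cell variables, as in the augmented space of \cite{Moo73}, and let the translation depend on the degree in this expansion (see Lemma \ref{lem:translation}).
\item We approach the bounds by thinned geometries (see Section \ref{sec:proof}).
\end{enumerate}
The constructions in the last step are adaptations of those of Milton \cite{Mil85} and Schulgasser \cite{Sch83}. What is new is that no cell material can do better.

\medskip
The sections are arranged as follows:
\begin{itemize}
\item Section \ref{sec:setting} defines cell materials and states the results.
\item Section \ref{sec:thinning} recalls what we need from homogenization and removes the thinning.
\item Section \ref{sec:comparison} compares different distributions and derives the planar bounds.
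\item Section \ref{sec:translation} derives the lower bounds in arbitrary dimension.
\item Section \ref{sec:proof} shows optimality and completes the proofs of the main theorems.
\item Section \ref{sec:examples} treats the lattice, perforated tessellations and the checkerboard.
\end{itemize}

\section*{Notation}

\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{General notation}
\begin{itemize}
\item $d\geq2$ and $k:=d-1$
\item $Q:=(0,1)^d$: Unit cube
\item $|U|$ and $\I_U$: Lebesgue measure and indicator function of a set $U$
\item $F:F'$ and $|F|$: Frobenius product and norm of matrices
\item $B\leq B'$: Order of symmetric matrices as quadratic forms
\end{itemize}
\end{minipage}}

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Notation defined in the text}
\begin{itemize}
\item $\A[a]$, $\A$, $G_d(\mu)$: Effective conductivities and their range (Section \ref{subsec:cell})
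\item $m=m_\mu$, $A$, $H$: Means of $\mu$ (Definition \ref{def:m})
\item $s_\mu(r)$, $s_\mu^{\pm}$: Self-consistent values (Definition \ref{def:s})
\item $\tilde A$, $\sB$, $\sS$, $\sC$: Two-phase quantities (Definition \ref{def:two})
\end{itemize}
\end{minipage}}

\section{Setting and main results}\label{sec:setting}

\subsection{Cell materials}\label{subsec:cell}

We fix $0<\alpha<\beta<\infty$ and a probability measure $\mu$ on $[\alpha,\beta]$. Let $\M$ be the set of measurable symmetric matrix fields $a$ on $Q$ with $\alpha I\leq a\leq\beta I$. Scalars are identified with multiples of $I$. The periodic effective conductivity of $a$ is the symmetric matrix $\A[a]$ given by
\[
\xi\cdot\A[a]\xi:=\min_{u\in H^1_{\mathrm{per}}(Q)}\int_Q(\xi+\nabla u)\cdot a(\xi+\nabla u)\dx x\,.
\]

\begin{defn}[Cell structure and cell material]\ \\
A \emph{cell structure} on $Q$ or on $\R^d$ is a partition, up to a null set, into at most countably many measurable sets $C_i$. Its \emph{marked field} is $a:=\sum_it_i\I_{C_i}$, where the marks $t_i$ are independent with distribution $\mu$.

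A cell structure on $\R^d$ is a \emph{cell material} with \emph{effective conductivity} $\A$ if $\A[a(L\,\cdot)]$ converges in probability to the deterministic matrix $\A$ as $L\to\infty$. It is \emph{isotropic} if $\A=\sigma I$. We write $G_d(\mu)$ for the closure of the set of all such $\sigma$.
\end{defn}

\begin{rem}[Examples]\label{rem:examples}\ \\
Periodic structures with bounded cells are cell materials. Here only the cells are periodic, and all marks are independent. The same holds for almost every realization of a stationary ergodic tessellation with bounded cells. In both cases the marked field is stationary and ergodic, so Theorem \ref{thm:facts} applies and $\A$ is the usual homogenized matrix.
\end{rem}

\begin{defn}[Means of $\mu$]\label{def:m}\ \\
For $y\in[0,\infty)$, we set
\[
m(y)=m_\mu(y):=\int\frac{t}{t+y}\dx\mu(t)\Big/\int\frac{1}{t+y}\dx\mu(t)\in[\alpha,\beta]\,.
\]
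This function extends continuously to $[0,\infty]$. Its end values are the harmonic mean $H:=m(0)$ and the arithmetic mean $A:=m(\infty)$.
\end{defn}

For $y\in(0,\infty)$, we have
\begin{equation}\label{eq:m}
\frac{m(y)}{m(y)+y}=\int\frac{t}{t+y}\dx\mu(t)\,,
\end{equation}
so $m(y)/y$ is strictly decreasing.

\subsection{Optimal bounds in the plane}

\begin{defn}[Self-consistent values]\label{def:s}\ \\
For $r\in[0,1]$, let $s_\mu(r)$ be the solution $s>0$ of
\begin{equation}\label{eq:s}
m(rs)\,m(s/r)=s^2\,.
\end{equation}
We set $s_\mu^-:=\min_{r\in[0,1]}s_\mu(r)$ and $s_\mu^+:=\max_{r\in[0,1]}s_\mu(r)$.
\end{defn}

The quotient $m(rs)m(s/r)/s^2$ is strictly decreasing in $s$ and jointly continuous in $(r,s)$. It is at least $1$ at $s=\alpha$ and at most $1$ at $s=\beta$. Hence $s_\mu$ is well defined and continuous. We have $s_\mu(0)=\sqrt{AH}$, and $s_\mu(1)$ is the solution $\sB$ of \eqref{eq:Bruggeman}. The parameter $r$ will reappear as the aspect ratio of elliptical cells.

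\begin{thm}[Range of planar cell materials]\label{thm:plane}\ \\
Let $d=2$. Every cell material satisfies
\begin{equation}\label{eq:plane}
s_\mu^-\leq\sqrt{\det\A}\leq s_\mu^+\,.
\end{equation}
Moreover,
\[
G_2(\mu)=[s_\mu^-,s_\mu^+]\,,
\]
and the conductivities of periodic isotropic cell materials are dense in this interval.
\end{thm}

\begin{defn}[Two phases]\label{def:two}\ \\
In the \emph{two-phase case}, $\mu=(1-p)\delta_\alpha+p\delta_\beta$ with $p\in(0,1)$. With $\tilde A:=p\alpha+(1-p)\beta$, we then have
\[
m(y)=\frac{Ay+\alpha\beta}{y+\tilde A}\,,\qquad\tilde AH=\alpha\beta\,,\qquad A-\tilde A=(2p-1)(\beta-\alpha)\,.
\]
Bruggeman's value $\sB$, Schulgasser's value $\sS$ and a third value $\sC$ are the positive solutions of
\begin{align}
\sB^2-(A-\tilde A)\sB&=\alpha\beta\,,\label{eq:sB}\\
\sS^2+(k-1)H\sS&=kAH\,,\label{eq:sS}\\
\sC&=m\big(k\,m(\sC/k)\big)\,.\label{eq:sC}
\end{align}
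\end{defn}

The last equation has exactly one solution because $m$ is increasing with values in $[\alpha,\beta]$ and $m(y)/y$ is strictly decreasing. For $d=2$, we have $\sS=\sqrt{AH}$ and $\sC=\sB$.

\begin{cor}[Bruggeman's formula is an optimal bound]\label{cor:two}\ \\
In the two-phase case,
\[
G_2(\mu)=\big[\sqrt{AH},\,\sB\big]\quad\text{if }p\geq\tfrac12\,,\qquad G_2(\mu)=\big[\sB,\,\sqrt{AH}\big]\quad\text{if }p\leq\tfrac12\,.
\]
\end{cor}

\begin{cor}[Converse of Dykhne's theorem]\label{cor:Dykhne}\ \\
All isotropic planar cell materials have the same conductivity $s$ if and only if $\mu$ is invariant under $t\mapsto s^2/t$.
\end{cor}

\subsection{Lower bounds in every dimension}

\begin{thm}[Two-phase lower bounds]\label{thm:space}\ \\
Let $d\geq2$ and consider the two-phase case.
\begin{enumerate}
\item If $p\geq\frac12$, every cell material satisfies $\frac1d\tr\A\geq\sS$. This is optimal: $\min G_d(\mu)=\sS$.
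\item If $p\leq\frac12$, every cell material satisfies $\frac1d\tr\A\geq\sC$.
\end{enumerate}
\end{thm}

The proofs of Theorems \ref{thm:plane} and \ref{thm:space} and of both corollaries are completed in Section \ref{subsec:conclusion}.

\begin{rem}[Comparison with earlier bounds]\ \\
Let $d\in\{2,3\}$ and let $\tilde m(y)=\alpha\beta/m(\alpha\beta/y)$ be the function $m$ with $p$ replaced by $1-p$. The three-point parameter of a cell material lies between $p$ and $1-p$. Taken over all cell shapes, Milton's improvement of Miller's lower bound \cite{Mil81,Tor02} therefore reads
\[
\sigma\geq m\big(k\min\{m(\alpha/k),\tilde m(\alpha/k)\}\big)\,.
\]
Theorem \ref{thm:space} is strictly stronger for every $p$. For $p\leq\frac12$, this follows from $\sC>\alpha$. For $p\geq\frac12$, it follows from $\sS=m(k\alpha\beta/\sS)<m(k\beta)=\alpha\beta/\tilde m(\alpha/k)$. As $\alpha\to0$, the earlier bound is of order $\alpha$, whereas $\sS$ is of order $\sqrt\alpha$. At the single point $p=\frac12$, the isotropic bound $\sS$ is known from \cite{Dyk71} for $d=2$ and from the phase interchange inequality \cite{ACLM88,Nes91} for $d=3$.
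\end{rem}

\subsection{Example: Random resistor networks}\label{subsec:lattice}

Give the edges of $\Z^d$ independent conductances with distribution $\mu$. Let $\K_n$ be the effective conductance of $\{0,\dots,n\}\times\{0,\dots,n-1\}^{d-1}$ between the faces $x_1=0$ and $x_1=n$. The numbers $n^{2-d}\K_n\in[\alpha,\beta]$ converge almost surely to a constant $\sigma_d(\mu)$ \cite{Koz87}. The conductivities of bond percolation and of its superconducting counterpart are the monotone limits
\[
\sigma_d^0(p):=\lim_{\alpha\downarrow0}\sigma_d\big((1-p)\delta_\alpha+p\delta_1\big)\,,\qquad
\sigma_d^\infty(q):=\lim_{\beta\uparrow\infty}\sigma_d\big((1-q)\delta_1+q\delta_\beta\big)\,.
\]
The first one agrees with the usual variational definition, since two infima can be exchanged.

\begin{thm}[Bounds on the lattice]\label{thm:lattice}\
\begin{enumerate}
\item We have $s_\mu^-\leq\sigma_2(\mu)\leq s_\mu^+$. For two phases, $\sB$ is thus an upper bound if $p\geq\frac12$ and a lower bound if $p\leq\frac12$.
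\item For $p\in[\frac12,1]$, we have $\sigma_2^0(p)\leq2p-1$.
\item For every $d\geq2$ and $0<q<p<1$, we have
\[
\sigma_d^0(p)\leq\Big(\sqrt{p(1-q)}-\sqrt{q(1-p)}\Big)^2\,\sigma_d^\infty(q)\,.
\]
\end{enumerate}
\end{thm}

This is proven in Section \ref{sec:examples}.

\begin{rem}[Critical exponents]\ \\
Suppose that $\sigma_d^0(p_c+\varepsilon)=\varepsilon^{\mathsf t+o(1)}$ and $\sigma_d^\infty(p_c-\varepsilon)=\varepsilon^{-\mathsf s+o(1)}$ as $\varepsilon\downarrow0$. Then Theorem \ref{thm:lattice} gives $\mathsf t\geq1$ for $d=2$, and $\mathsf s+\mathsf t\geq2$ in every dimension.
\end{rem}

\section{Thinning and convergence of effective conductivities}\label{sec:thinning}

Besides $\A[a]$, we use the Dirichlet matrix $\A_D[a]$, defined with $H_0^1(Q)$ in place of $H^1_{\mathrm{per}}(Q)$, and the Neumann matrix $\A_N[a]$, defined by
\[
\eta\cdot\A_N[a]^{-1}\eta:=\max_{u\in H^1(Q)}\int_Q\big(2\eta\cdot\nabla u-\nabla u\cdot a\nabla u\big)\dx x\,.
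\]
All three matrices equal $a$ if $a$ is constant. Recall that $a_n$ \emph{H-converges} to $a$ if the solutions and fluxes of all Dirichlet problems converge weakly. The following facts hold for any ellipticity constants.

\begin{thm}[Standard facts \cite{All02,BP04,JKO94,Kel64,Men75}]\label{thm:facts}\
\begin{enumerate}
\item[(F1)] H-convergence is induced by a metric $d_H$ for which $\M$ is compact. It commutes with rigid motions and dilations. It is local: it passes to open subsets, and it holds on $Q$ if it holds on finitely many open sets that cover $Q$ up to a null set.
\item[(F2)] The maps $\A[\cdot]$, $\A_D[\cdot]$ and $\A_N[\cdot]$ are continuous on $(\M,d_H)$.
\item[(F3)] If a random field $a$ is stationary and ergodic under $\Z^d$ or $\R^d$, then almost surely $a(L\,\cdot)$ H-converges to a deterministic constant $\A$, and
\[
\big(\E\,\A_N[a]^{-1}\big)^{-1}\leq\A\leq\E\,\A_D[a]\,.
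\]
If $a$ is deterministic and $\Z^d$-periodic, then $\A=\A[a]$.
\item[(F4)] If $d=2$, then $\A[a/\det a]=\A[a]/\det\A[a]$. For scalar $a$, the left side is $\A[1/a]$.
\end{enumerate}
\end{thm}

\begin{defn}[Thinned field]\ \\
A \emph{thinned field} on $Q$ carries independent marks with distribution $\mu$ on finitely many disjoint cells. On the \emph{remainder} $U$, which is the complement of these cells, it equals a deterministic constant $S\in\M$, called the \emph{filling}.
\end{defn}

The next lemma shows that the content of a small remainder is irrelevant. It is analogous to the convergence of effective conductivities in \cite[Section 3]{HJV21}. Ellipticity makes it uniform in the geometry.

\begin{lem}[Removing the thinning]\label{lem:remove}\ \\
If $a_n,a_n'\in\M$ and $\|a_n-a_n'\|_{L^1(Q)}\to0$, then $d_H(a_n,a_n')\to0$ and $\A[a_n]-\A[a_n']\to0$.
\end{lem}

\begin{proof}
By (F1) and (F2), it suffices to show that H-limits along a common subsequence agree. Let $u_n,u_n'\in H_0^1(Q)$ solve the two equations with the same smooth right-hand side. By Meyers' estimate \cite{Mey63}, $\nabla u_n$ is bounded in $L^{2+\varepsilon}(Q)$ for some $\varepsilon>0$. H\"older's inequality then gives $g_n:=(a_n-a_n')\nabla u_n\to0$ in $L^2(Q)$. Testing with $u_n-u_n'$ yields $\alpha\|\nabla u_n-\nabla u_n'\|_{L^2}\leq\|g_n\|_{L^2}$. So the solutions have the same weak limits, and so do the fluxes.
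\end{proof}

\begin{cor}[Finitely many cells suffice]\label{cor:finite}\ \\
Let $\Psi$ be a continuous function of positive definite matrices. Assume that $\E\,\Psi(\A[a])\geq0$ for the marked field of every finite cell structure on $Q$. Then $\Psi(\A)\geq0$ for every cell material.
\end{cor}

\begin{proof}
Given a countable structure on $Q$, keep its first $n$ cells and treat the remainder as one cell. The volume of the remainder tends to $0$. By Lemma \ref{lem:remove} and bounded convergence, the assumption extends to countable structures. We apply it to $a(L\,\cdot)$ restricted to $Q$ and let $L\to\infty$.
\end{proof}

\section{Comparison of mark distributions}\label{sec:comparison}

\subsection{Exchanging one cell at a time}

We start with a version of the representation in \cite{Ber78,GP83}.

\begin{lem}[Dependence on a single mark]\label{lem:single}\ \\
Fix $a\in\M$, a measurable set $C\subset Q$ and $\xi\in\R^d$. There is a finite positive measure $\rho$ on $[0,1]$ such that for all $t>0$
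\[
f(t):=\xi\cdot\A\big[a\I_{Q\setminus C}+t\I_C\big]\xi=\int_{[0,1]}\frac{t}{z+(1-z)t}\dx\rho(z)\,.
\]
\end{lem}

\begin{proof}
Let $\mathcal J$ be the space of periodic divergence-free fields in $L^2(Q;\R^d)$. The dual variational principle reads
\[
f(t)=\max_{j\in\mathcal J}\Big\{2\int_Q\xi\cdot j-\int_{Q\setminus C}j\cdot a^{-1}j-\frac1t\int_C|j|^2\Big\}\,.
\]
We make $\mathcal J$ a Hilbert space with $\langle j,j\rangle:=\int_{Q\setminus C}j\cdot a^{-1}j+\int_C|j|^2$. There are $\ell\in\mathcal J$ and a self-adjoint operator $0\leq Z\leq1$ with $\langle\ell,j\rangle=\int_Q\xi\cdot j$ and $\langle j,Zj\rangle=\int_C|j|^2$. Thus
\[
f(t)=\big\langle\ell,(1-Z+t^{-1}Z)^{-1}\ell\big\rangle\,.
\]
We take for $\rho$ the spectral measure of $Z$ with respect to $\ell$.
\end{proof}

\begin{thm}[Comparison]\label{thm:comparison}\ \\
Let $\mu,\nu$ be probability measures with compact support in $(0,\infty)$ such that $m_\mu\leq m_\nu$ on $(0,\infty)$. Then, for every finite cell structure on $Q$,
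\[
\E_\mu\,\A[a]\leq\E_\nu\,\A[a]\,,
\]
where the index is the distribution of the marks.
\end{thm}

\begin{proof}
For $z\in(0,1)$ and $y:=z/(1-z)$, the integrand in Lemma \ref{lem:single} equals $(1+y)\,t/(t+y)$. By \eqref{eq:m}, its $\mu$-integral is at most its $\nu$-integral. By continuity, this also holds for $z\in\{0,1\}$. Hence $\int f\dx\mu\leq\int f\dx\nu$ for every $f$ as in the lemma.

We now switch the marks from $\mu$ to $\nu$ one after the other. Conditionally on all other marks, no switch decreases the expectation of $\xi\cdot\A[a]\xi$.
\end{proof}

\subsection{Comparing a distribution with its dual}

For $s>0$, let $\mu^s$ be the image of $\mu$ under $t\mapsto s^2/t$. Definition \ref{def:m} gives
\begin{equation}\label{eq:dual}
m_{\mu^s}(y)=\int\frac{s^2}{s^2+yt}\dx\mu(t)\Big/\int\frac{t}{s^2+yt}\dx\mu(t)=\frac{s^2}{m_\mu(s^2/y)}\,.
\end{equation}

\begin{lem}[Planar bounds]\label{lem:plane}\ \\
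We have $m_\mu\leq m_{\mu^s}$ for $s=s_\mu^+$ and $m_\mu\geq m_{\mu^s}$ for $s=s_\mu^-$. Every planar cell material satisfies \eqref{eq:plane}.
\end{lem}

\begin{proof}
Let $s=s_\mu^+$. For $r\in(0,1]$, we have $s\geq s_\mu(r)$ and hence $m(rs)m(s/r)\leq s^2$. By the symmetry $r\leftrightarrow1/r$, this holds for all $r>0$. With $y=rs$, Equation \eqref{eq:dual} gives $m_\mu(y)\leq m_{\mu^s}(y)$.

Theorem \ref{thm:comparison} and (F4) now yield, for every finite cell structure,
\[
\E_\mu\,\A[a]\leq\E_\mu\,\A[s^2/a]=s^2\,\E_\mu\frac{\A[a]}{\det\A[a]}\,.
\]
Corollary \ref{cor:finite} with $\Psi(B):=(s^2/\det B-1)\tr B$ shows $\det\A\leq s^2$. For $s=s_\mu^-$, all inequalities are reversed and we use $-\Psi$.
\end{proof}

\section{Translations that depend on the degree}\label{sec:translation}

Throughout this section, we consider the two-phase case in dimension $d\geq2$. The substitute for planar duality is the quadratic form
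\[
T(F):=(\tr F)^2-\tr(F^2)\,,\qquad F\in\R^{d\times d}\,.
\]
Its eigenvalues are $k$ on multiples of $I$, $-1$ on symmetric trace-free matrices and $1$ on antisymmetric matrices. They all lie in $[-1,k]$. Integration by parts shows that
\begin{equation}\label{eq:null}
\int_QT(B+\nabla u)\dx x=T(B)\qquad\text{for }B\in\R^{d\times d},\ u\in H^1_{\mathrm{per}}(Q;\R^d)\,.
\end{equation}
The classical translation method subtracts one multiple of $T$ from the energy. Independence allows us to subtract a whole sequence of multiples.

\begin{lem}[Translation bound]\label{lem:translation}\ \\
Let $(c_n)_{n\geq0}$ be real numbers such that all polynomials
\[
P_n(\lambda):=\alpha\beta-\lambda\big(\tilde Ac_n+Ac_{n+1}\big)+\lambda^2c_nc_{n+1}
\]
are positive on $(-1,k)$. Then every cell material satisfies $\frac1d\tr\A\geq kc_0$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:finite}, it suffices to show $\E\tr\A[a]\geq dkc_0$ for finitely many cells $C_1,\dots,C_N$.

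1. Let $w:=\sqrt{p(1-p)}\,(\beta-\alpha)$ and $\chi_i:=(t_i-A)/w$. The products $\chi_K:=\prod_{i\in K}\chi_i$ with $K\subset\{1,\dots,N\}$ form an orthonormal basis of the functions of the marks. A direct computation gives
\[
\E[t_i]=A\,,\qquad\E[t_i\chi_i]=w\,,\qquad\E[t_i\chi_i^2]=\tilde A\,,\qquad A\tilde A-w^2=\alpha\beta\,.
\]
We collect the $d$ periodic minimizers in $F=I+\nabla u$, so that $\tr\A[a]=\int_Qa|F|^2$, and expand $F=\sum_KF_K\chi_K$. Then $F_\emptyset-I$ and all $F_K$ with $K\neq\emptyset$ are gradients of periodic functions. By \eqref{eq:null},
\begin{equation}\label{eq:levels}
\int_QT(F_\emptyset)=dk\,,\qquad\int_QT(F_K)=0\quad\text{for }K\neq\emptyset\,.
\end{equation}

2. The matrix
\[
\begin{pmatrix}A-\lambda c_n&w\\ w&\tilde A-\lambda c_{n+1}\end{pmatrix}
\]
has determinant $P_n(\lambda)$ and is positive definite at $\lambda=0$. By continuity, it is positive semi-definite for all $\lambda\in[-1,k]$. Decomposing $X,Y\in\R^{d\times d}$ along the eigenspaces of $T$, we obtain
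\begin{equation}\label{eq:pair}
A|X|^2+2w\,X:Y+\tilde A|Y|^2\geq c_nT(X)+c_{n+1}T(Y)\,.
\end{equation}

3. On $C_i$, we have $a=t_i$. We pair each $K\not\ni i$ with $K':=K\cup\{i\}$. Independence and \eqref{eq:pair} give, almost everywhere on $C_i$,
\[
\E\big[a|F|^2\big]=\sum_{K\not\ni i}\Big(A|F_K|^2+2w\,F_K:F_{K'}+\tilde A|F_{K'}|^2\Big)\geq\sum_Kc_{\#K}\,T(F_K)\,.
\]
The last expression no longer involves $i$. Integrating over $Q$ and using \eqref{eq:levels} finishes the proof.
\end{proof}

\begin{lem}[Choice of the sequence]\label{lem:choice}\ \\
Every cell material satisfies $\frac1d\tr\A\geq\sS$ if $p\geq\frac12$, and $\frac1d\tr\A\geq\sC$ if $p\leq\frac12$.
\end{lem}

\begin{proof}
1. Let $p\geq\frac12$, so that $\tau:=\tilde A/A\in(0,1]$. We set
\[
c_0:=\frac{\sS}{k}\,,\qquad c_1:=-\frac{\alpha\beta}{\sS}\,,\qquad c_{n+2}:=\tau^2c_n\,.
\]
Then $c_0c_1=-\alpha\beta/k$. By \eqref{eq:sS} and $\tilde AH=\alpha\beta$,
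\[
\tilde Ac_0+Ac_1=\frac{\tilde A}{k\sS}\big(\sS^2-kAH\big)=-\frac{k-1}{k}\,\alpha\beta\,.
\]
Hence $P_0(\lambda)=\alpha\beta(1+\lambda)(1-\lambda/k)$, which is positive on $(-1,k)$. The recursion gives $P_{n+1}(\lambda)=P_n(\tau\lambda)$, so all $P_n$ are positive there. Lemma \ref{lem:translation} applies.

2. Let $p\leq\frac12$, so that $\tilde A\geq A$. With $x:=\sC/k$ and $z:=m(x)$, we set $c_n:=x$ for even $n$ and $c_n:=-z$ for odd $n$. Only two polynomials occur:
\[
P_0(\lambda)=\alpha\beta-\lambda(\tilde Ax-Az)-\lambda^2xz\,,\qquad P_1(\lambda)=\alpha\beta-\lambda(Ax-\tilde Az)-\lambda^2xz\,.
\]
Equation \eqref{eq:sC} states $kx=m(kz)$, which is $P_0(k)=0$. The identity $z=m(x)$ is $P_1(-1)=0$. Since
\[
P_1(\lambda)-P_0(\lambda)=\lambda(\tilde A-A)(x+z)\,,
\]
we also have $P_1(k)\geq0$ and $P_0(-1)\geq0$. Both polynomials are concave and positive at $0$, hence positive on $(-1,k)$. Lemma \ref{lem:translation} applies again.
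\end{proof}

\section{Proof of main theorems (Theorems \ref{thm:plane} and \ref{thm:space})}\label{sec:proof}

It remains to construct cell materials that approach the bounds.

\begin{defn}[Attainable fields]\ \\
A deterministic field $b\in\M$ is \emph{attainable} if there are finite cell structures on $Q$ whose marked fields satisfy $d_H(a_n,b)\to0$ in probability.
\end{defn}

By a diagonal argument, the attainable fields form a closed subset of $(\M,d_H)$.

\subsection{From uniaxial to isotropic materials}

The following lemma rests on Schulgasser's sphere assemblage \cite{Sch83}.

\begin{lem}[Sphere assemblage]\label{lem:sphere}\ \\
Assume that the constant $S=\diag(\lambda_1,\lambda_2,\dots,\lambda_2)$ is attainable, and let $\sigma>0$ solve
\[
\sigma^2+(k-1)\lambda_1\sigma=k\lambda_1\lambda_2\,.
\]
Then $\sigma$ is a limit of conductivities of periodic isotropic cell materials.
\end{lem}

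\begin{proof}
1. We may dilate, move and restrict the structures that approximate $S$. By (F1), a field is therefore attainable if it equals a rotated copy of $S$ on each cube of a finite grid. By Lemma \ref{lem:remove} and closedness, so is every measurable field whose values are rotated copies of $S$.

2. On the unit ball, let $\hat x:=x/|x|$ and $b:=\lambda_1\,\hat x\otimes\hat x+\lambda_2(I-\hat x\otimes\hat x)$. The exponent $\gamma:=\sigma/\lambda_1>0$ satisfies $\lambda_1\gamma(\gamma+k-1)=k\lambda_2$. Hence $u(x):=|x|^\gamma\,\xi\cdot\hat x$ is an $H^1$-solution of $\nabla\cdot(b\nabla u)=0$. On the unit sphere, it has the values $\xi\cdot x$ and the normal flux $\sigma\,\xi\cdot\hat x$.

We fill $Q$, up to a null set, with disjoint balls and put a rescaled copy of $b$ into each of them. Call this field $b$ again. The rescaled copies of $u-\xi\cdot x$ add up to some $v\in H_0^1(Q)$ with
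\[
\int_Q\big(b(\xi+\nabla v)-\sigma\xi\big)\cdot\nabla\varphi\dx x=0\qquad\text{for all }\varphi\in H^1(Q)\,,
\]
because this identity holds on every ball. So $v$ is the periodic minimizer, and the choice $\varphi=\xi\cdot x+v$ gives $\A[b]=\sigma I$. We extend $b$ periodically. The fields $b(n\,\cdot)$ are attainable by Step 1 and H-converge to $\sigma I$. Thus $\sigma I$ is attainable.

3. Take finite structures that approximate $\sigma I$. We intersect their cells with a fundamental simplex for the symmetry group of $Q$ and use all images under this group as separate cells. By (F1), the new marked fields $a_n$ still converge to $\sigma I$ in probability.

Next, we use all $\Z^d$-translates as separate cells. This gives periodic cell materials. Their effective conductivities commute with the symmetries of the cube, so they have the form $\sigma_nI$. By (F2) and bounded convergence, both sides of the estimate in (F3) tend to $\sigma I$. Hence $\sigma_n\to\sigma$.
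\end{proof}

\subsection{Thinned packings of ellipses}

We adapt the iteration of \cite{Mil85,Ave87} to ellipses with independent marks.

\begin{lem}[Self-consistent matrices are attainable]\label{lem:ellipse}\ \\
Let $d=2$, $r\in(0,1]$ and $s:=s_\mu(r)$. Then $S:=\diag\big(m(rs),m(s/r)\big)$ is attainable.
\end{lem}

\begin{proof}
We write $y_1:=rs$, $y_2:=s/r$ and $\lambda_i:=m(y_i)$. By \eqref{eq:s}, $\det S=s^2$. Let $D$ be an ellipse with semi-axes $r$ and $1$ in the directions $e_1$ and $e_2$.

1. \emph{One ellipse.} Let $a^t$ equal $t$ on $D$ and $S$ on $\R^2\setminus D$. The substitution $x_i=\sqrt{\lambda_i}\,x_i'$ makes the exterior isotropic and turns $D$ into an ellipse with depolarization factors $\lambda_i/(\lambda_i+y_i)$. By the classical solution for an elliptical inclusion \cite[Chapter 7]{Mil02}, an applied field $\xi$ produces in $D$ the constant field with components $\xi_i(\lambda_i+y_i)/(t+y_i)$. Consequently,
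\begin{equation}\label{eq:one}
\inf_{v\in C_c^\infty(\R^2)}\int_{\R^2}\Big((\xi+\nabla v)\cdot a^t(\xi+\nabla v)-\xi\cdot S\xi\Big)\dx x=|D|\sum_{i=1}^2\xi_i^2\,(\lambda_i+y_i)\,\frac{t-\lambda_i}{t+y_i}\,.
\end{equation}
The $\mu$-integral of the right side vanishes, because $\lambda_i=m(y_i)$.

2. \emph{A dilute array.} For $R>2$, we place a copy of $D$ at the center of every square of the grid $R\Z^2$. The copies receive independent marks, and the rest of the plane receives a constant $B\in\M$. Let $\Phi_R(B)$ be the homogenized matrix of this field.

If $v$ in \eqref{eq:one} is restricted to the square of side $R$ around $D$, the infimum decreases to \eqref{eq:one} as $R\to\infty$. By monotone convergence, its $\mu$-integral tends to $0$. The Dirichlet bound in (F3) therefore gives
\[
\Phi_R(S)\leq S+o(R^{-2})\,I\,.
\]
For the opposite bound, we apply $a\mapsto s^2a/\det a$ to the array. This leaves $S$ unchanged and replaces $\mu$ by $\mu^s$. By \eqref{eq:dual}, $m_{\mu^s}(y_1)=s^2/\lambda_2=\lambda_1$ and likewise $m_{\mu^s}(y_2)=\lambda_2$. So the same estimate holds for the new array, and by (F4) it reads
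\[
s^2\,\Phi_R(S)/\det\Phi_R(S)\leq S+o(R^{-2})\,I\,.
\]
Since $B/\det B$ is $B^{-1}$ conjugated by a quarter turn, this means $\Phi_R(S)^{-1}\leq S^{-1}+o(R^{-2})\,I$. Altogether, there are $\theta_R\geq1$ with $\theta_R=1+o(R^{-2})$ such that $\theta_R^{-1}S\leq\Phi_R(S)\leq\theta_RS$.

By monotonicity and homogeneity of the homogenized matrix, $\theta^{-1}S\leq B\leq\theta S$ implies $\theta^{-1}\Phi_R(S)\leq\Phi_R(B)\leq\theta\Phi_R(S)$ for $\theta\geq1$. Hence the iterates satisfy
\begin{equation}\label{eq:iterates}
\theta_R^{-j}S\leq\Phi_R^j(S)\leq\theta_R^{j}S\,.
\end{equation}

3. \emph{Iteration.} We call a pair $(B,\phi)$ \emph{reachable} if there are thinned fields $a_n$ with filling $S$ and remainders $U_n$ such that $d_H(a_n,B)\to0$ in probability and $\I_{U_n}$ converges weakly-$*$ to the constant $\phi$. Both convergences are metrizable here, so limits of reachable pairs are reachable. The pair $(S,1)$ is reachable without any cells.

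If $(B,\phi)$ is reachable, then so is
\[
\Big(\Phi_R(B),\ \big(1-|D|R^{-2}\big)\phi\Big)\,.
\]
Indeed, shrink the array of Step 2 by a factor $L$, give its ellipses fresh marks and use $a_n$ outside of them. This is a thinned field on $Q$. As $n\to\infty$, it converges in probability to the shrunken array with background $B$, by locality. As $L\to\infty$, that array converges to $\Phi_R(B)$ by (F3). The indicators of the remainders converge to the stated constant in the same iterated limit, and we pick a diagonal sequence.

We apply this $j=\lfloor MR^2\rfloor$ times to $(S,1)$, where $M>0$ is fixed. As $R\to\infty$, we have $\theta_R^j\to1$. By \eqref{eq:iterates}, the pair $(S,e^{-M|D|})$ is reachable. Letting $M\to\infty$, so is $(S,0)$.

4. \emph{Removing the thinning.} We now have thinned fields that converge to $S$ with $|U_n|\to0$. We declare $U_n$ to be one more cell. By Lemma \ref{lem:remove}, the limit does not change.
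\end{proof}

\subsection{Conclusion}\label{subsec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Lemma \ref{lem:plane} gives \eqref{eq:plane}. Let $r\in(0,1]$. By Lemma \ref{lem:ellipse} and Lemma \ref{lem:sphere} with $k=1$, the number $\sqrt{\det S}=s_\mu(r)$ is a limit of conductivities of periodic isotropic cell materials. Since $s_\mu$ is continuous on $[0,1]$, these numbers are dense in $[s_\mu^-,s_\mu^+]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
Lemma \ref{lem:choice} gives both bounds. Cut $Q$ into $n$ equal slabs orthogonal to $e_1$. By the law of large numbers, the marked fields and their reciprocals converge weakly-$*$ to $A$ and $1/H$. By the formula for layered media \cite[Chapter 1]{All02}, $\diag(H,A,\dots,A)$ is attainable. Lemma \ref{lem:sphere} and \eqref{eq:sS} yield $\sS\in G_d(\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
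Let $r\in(0,1]$. After clearing denominators, \eqref{eq:s} becomes
\[
\Big[(As+\alpha\beta)^2-s^2(s+\tilde A)^2\Big]+\Big(r+\frac1r-2\Big)\,s\tilde A\,\Big[AH-s^2\Big]=0\,.
\]
The first square bracket has the sign of $\sB-s$, and the second has the sign of $\sqrt{AH}-s$. So $s_\mu(r)$ lies between $s_\mu(1)=\sB$ and $s_\mu(0)=\sqrt{AH}$. At $s=\sqrt{AH}$,
\[
s^2-(A-\tilde A)s-\alpha\beta=(A-\tilde A)\big(H-\sqrt{AH}\big)\,.
\]
Since $H<A$, Equation \eqref{eq:sB} shows that $\sqrt{AH}\leq\sB$ if and only if $p\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Dykhne}]
By Theorem \ref{thm:plane}, $G_2(\mu)=\{s\}$ holds if and only if \eqref{eq:s} holds for all $r$. By \eqref{eq:dual}, this means $m_\mu=m_{\mu^s}$. By \eqref{eq:m}, the function $m_\mu$ determines the Stieltjes transform of $\mu$ and hence $\mu$ itself.
\end{proof}

\section{Example: Resistor networks and tessellations}\label{sec:examples}

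\subsection{Proof of Theorem \ref{thm:lattice} (bounds on the lattice)}

By Thomson's principle, $\K_n$ is the maximum of $2\,\mathrm{flux}(j)-\sum_ej_e^2/t_e$ over all flows $j$ between the two faces. Hence the proofs of Lemma \ref{lem:single} and Theorem \ref{thm:comparison} apply with edges as cells. Letting $n\to\infty$, we obtain in every dimension
\begin{equation}\label{eq:latticecomparison}
m_\mu\leq m_\nu\quad\Longrightarrow\quad\sigma_d(\mu)\leq\sigma_d(\nu)\,.
\end{equation}

1. For $d=2$, the planar dual of our box is the same box turned by a right angle. If dual edges carry reciprocal conductances, the left-right conductance of the box is the reciprocal of the bottom-top conductance of its dual. So $\K_n$ under $\mu^s$ has the law of $s^2/\K_n$ under $\mu$, and
\[
\sigma_2(\mu^s)=s^2/\sigma_2(\mu)\,.
\]
The first part of Lemma \ref{lem:plane} and \eqref{eq:latticecomparison} now give $s_\mu^-\leq\sigma_2(\mu)\leq s_\mu^+$. For two phases, these end points were identified in Corollary \ref{cor:two}.

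2. Let $\beta=1$ and $p\in[\frac12,1)$. By \eqref{eq:sB}, we have $\sB\to2p-1$ as $\alpha\downarrow0$, so the claim follows from Point 1. The case $p=1$ is trivial.

3. Let $\kappa>\kappa_0:=\big(\sqrt{p(1-q)}-\sqrt{q(1-p)}\big)^2$ and set
\[
\mu_\alpha:=(1-p)\delta_\alpha+p\delta_1\,,\qquad\nu_\beta:=(1-q)\delta_\kappa+q\delta_\beta\,.
\]
As $\alpha\downarrow0$ and $\beta\uparrow\infty$, we have locally uniformly on $[0,\infty)$
\[
m_{\mu_\alpha}(y)\to g(y):=\frac{py}{y+1-p}\,,\qquad m_{\nu_\beta}(y)\to h(y):=\frac{qy+\kappa}{1-q}\,.
\]
With $x:=y+1-p$, the inequality of arithmetic and geometric means gives
\[
(1-q)g(y)-qy=p(1-q)+q(1-p)-\frac{p(1-p)(1-q)}{x}-qx\leq\kappa_0\,.
\]
Thus $h-g\geq\kappa-\kappa_0>0$. Fix $Y$ with $h(Y)>1$. For small $\alpha$ and large $\beta$, we have $m_{\mu_\alpha}\leq m_{\nu_\beta}$ on $[0,Y]$ and $m_{\nu_\beta}(Y)>1$. Since $m_{\mu_\alpha}\leq1$ and $m_{\nu_\beta}$ is increasing, the inequality extends to $[0,\infty)$. By \eqref{eq:latticecomparison},
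\[
\sigma_d^0(p)\leq\sigma_d(\mu_\alpha)\leq\sigma_d(\nu_\beta)\leq\kappa\,\sigma_d^\infty(q)\,.
\]
Letting $\kappa\downarrow\kappa_0$ finishes the proof.\qed

\subsection{Perforated tessellations and the checkerboard}

\begin{cor}[Independently removed cells]\ \\
Consider a stationary ergodic planar tessellation with bounded cells, for instance the Poisson--Voronoi tessellation. Keep every cell independently with probability $p\in(0,1)$ and turn the others into holes. The effective conductivity $\A^0$ of the perforated plane satisfies
\[
\sqrt{\det\A^0}\leq\max\{2p-1,\,0\}\,.
\]
In particular, for $p\leq\frac12$ the perforated plane is never statistically connected in the sense of \cite{HJV21}.
\end{cor}

\begin{proof}
By definition, $\xi\cdot\A^0\xi$ is the infimum of the mean of $|\xi+v|^2$ times the indicator of the kept cells, taken over stationary potential fields $v$ with mean zero. Giving the holes a conductivity $\alpha\in(0,1)$ can only increase it. By Remark \ref{rem:examples}, Theorem \ref{thm:plane} and Corollary \ref{cor:two} with $\beta=1$, we get $\sqrt{\det\A^0}\leq\max\{\sB,\sqrt{AH}\}$. We let $\alpha\downarrow0$.
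\end{proof}

\begin{rem}[Random checkerboard]\ \\
For unit squares as cells and $p>\frac12$, Corollary \ref{cor:two} gives
\[
\liminf_{\alpha/\beta\to0}\frac{\sigma}{\sqrt{\alpha\beta}}\geq\sqrt{\frac{p}{1-p}}>1\,.
\]
In \cite{BG94}, the asymptotics $\sigma\sim\sqrt{\alpha\beta}$ is stated for a whole interval of $p$ around $\frac12$. The bound above and its counterpart for $p<\frac12$ show that the prefactor $1$ can only hold at $p=\frac12$.
\end{rem}

\end{document}
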